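\documentclass[12pt]{article}
\usepackage{a4,enumerate,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\eps\varepsilon
\newcommand\sm\setminus
\newcommand\sub\subseteq
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\PP{{\mathcal P}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\UU{{\mathcal U}}
\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\DeclareMathOperator{\cost}{cost}

\title{\textbf{Packing thin spanning trees}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Every $2k$-edge-connected graph is shown to contain $k$
  edge-disjoint spanning trees, each of which uses at most a $C/k$
  fraction of every cut, where $C$ is an absolute constant. The number
  of trees and the order of the bound are both best possible.
\end{abstract}

\section{Introduction}\label{sec:intro}

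Let $G=(V,E)$ be a graph and $X\sub E$. For $U\sub V$, let $d_X(U)$ be
the number of edges of $X$ with exactly one end in $U$. For a partition
$\PP$ of $V$, let $e_X(\PP)$ be the number of edges of $X$ joining
different parts. The subscript is omitted when $X=E$. (Graphs are
finite and have at least two vertices. Parallel edges are allowed;
loops occur only in the auxiliary graph $\Gamma$ below.)
Nash-Williams~\cite{NW} and Tutte~\cite{Tut} determined how many
spanning trees can be packed in a graph:

\begin{theorem}\label{t:nwt}
  A graph has $k$ edge-disjoint spanning trees if and only if
  $e(\PP)\geq k(|\PP|-1)$ for every partition $\PP$ of its vertex set.
  In particular, every $2k$-edge-connected graph has $k$ edge-disjoint
  spanning trees.
\end{theorem}

Neither this theorem nor its counterpart for covering by forests says
what the trees or forests look like. For coverings, Kaiser, Montassier
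and Raspaud~\cite{KMR} showed that fractional arboricity at most
$k+1/(3k+2)$ allows the last of $k+1$ forests to be a matching. The
sharp bound, for a last forest of any given maximum degree, is the Nine
Dragon Tree theorem of Jiang and Yang~\cite{JY}.

For packings, the corresponding restriction concerns cuts. A set
$X\sub E$ is \emph{$\alpha$-thin} if $d_X(U)\leq\alpha\,d(U)$ for all
$U\sub V$. If a plane graph is decomposed into a spanning tree and a
matching, then the matching contains at most half of each cycle, so it
becomes a $\frac12$-thin spanning tree in the dual. Using forest
decompositions of this kind, Merker and Postle~\cite{MP} found two
edge-disjoint $\frac{18}{19}$-thin spanning trees in every
6-edge-connected planar graph, and Mies and Moore~\cite{MM} found a
$\frac45$-thin spanning tree in every 5-edge-connected planar graph.

Goddyn~\cite{God} conjectured that in any graph, large
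edge-connectivity forces an arbitrarily thin spanning tree. For
$k$-edge-connected graphs, Oveis Gharan and Saberi~\cite{OS} obtained
thinness $O(1/k)$ in the planar case, and Anari and Oveis
Gharan~\cite{AO} obtained $(\log\log|V|)^{O(1)}/k$ in general. The
conjecture was recently proved in its strong form~\cite{OAI}:

\begin{theorem}\label{t:thin}
  There is a constant $C$ such that every $k$-edge-connected graph has
  a $C/k$-thin spanning tree.
\end{theorem}

Deleting such a tree lowers the edge-connectivity by at most $C$.
Repeated use of Theorem~\ref{t:thin} therefore gives edge-disjoint
$O(1/k)$-thin trees, but only a fraction of the number promised by
Theorem~\ref{t:nwt}. (For related results on deleting many spanning
trees while retaining connectivity, see Klein, Olver and
Yeoh~\cite{KOY}.) We show that the two theorems hold simultaneously,
without the loss of a single tree:

\begin{theorem}\label{t:main}
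  There is a constant $C$ such that every $2k$-edge-connected graph has
  $k$ edge-disjoint $C/k$-thin spanning trees.
\end{theorem}

A long cycle with each edge replaced by $k$ parallel edges shows that
this is optimal up to the value of $C$. It has too few edges for $k+1$
trees, and any spanning tree contains at least a $1/(2k)$ fraction of a
minimum cut.

We prove a stronger statement. Its hypothesis is the partition
condition of Theorem~\ref{t:nwt}, with a surplus required only for parts
with a very large boundary. Its conclusion also controls the unions of
consecutive members of the packing, from above and from below.

\begin{theorem}\label{t:general}
  For every $\Lambda\geq1$ there is a constant $C$ with the following
  property. Let $k$ be a positive integer and let $G=(V,E)$ be a graph
  such that
  \begin{equation}\label{eq:hyp}
    e(\PP)\;\geq\; k(|\PP|-1)+\frac1\Lambda
    \sum_{U\in\PP,\ d(U)>\Lambda k} d(U)
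  \end{equation}
  for every partition $\PP$ of $V$. Then $E$ can be partitioned into the
  edge sets $E_1,\dots,E_k$ of connected spanning subgraphs so that the
  union $X$ of any $m$ consecutive sets satisfies
  \begin{equation}\label{eq:goal}
    \Bigl|d_X(U)-\frac mk\,d(U)\Bigr|\;\leq\;\frac{Cm^{9/10}}k\,d(U)
    \qquad\text{for all }U\sub V.
  \end{equation}
\end{theorem}

If $G$ is $2k$-edge-connected and $|\PP|\geq2$, then
\begin{equation*}
  e(\PP)=k(|\PP|-1)+k+\sum_{U\in\PP}\Bigl(\frac{d(U)}2-k\Bigr).
\end{equation*}
Each term of the sum is nonnegative, and it is at least $d(U)/4$ when
$d(U)>4k$. Thus \eqref{eq:hyp} holds with $\Lambda=4$, and the case
$m=1$ of \eqref{eq:goal} gives Theorem~\ref{t:main}. Because of the spare
term $k$, the trees can even avoid any $k$ prescribed edges, as in
Catlin's refinement of Theorem~\ref{t:nwt} (see~\cite{CLS}). We do not
know whether the sum in \eqref{eq:hyp} can be omitted altogether.

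The proofs in~\cite{AO,OAI} find thin trees among edges of low effective
resistance and discard the other edges. We cannot do this, since in a
$2k$-regular graph the trees must use all but $k$ edges. Instead, we show
that most of the troublesome edges can be approximated by chains of
shorter edges, along which rounding errors can be cancelled. This lets us
divide \emph{all} the edges into thin pieces. Each tree is then allowed
to use two pieces that are adjacent in a ten-dimensional grid, and the
matroid union theorem gives the exact packing.

Theorem~\ref{t:thin} is not used, but several ideas from earlier work
are. Matrices that are bounded only on cuts, and their analysis in
$\ell_1$, are due to Anari and Oveis Gharan~\cite{AO}. The use of
Brouwer's theorem to interpolate between such matrices comes
from~\cite{OAI}, and repeated halving appears in~\cite{HO,OAI}.

Section~\ref{sec:matroid} gives a criterion for packing trees in
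prescribed pieces. Section~\ref{sec:metric} contains the geometric part
of the argument, which is used in Section~\ref{sec:sign} to halve an
arbitrary set of edges. Theorem~\ref{t:general} is proved in
Section~\ref{sec:proof}. All constants implicit in the $O$-notation are
absolute.

\section{Matroids}\label{sec:matroid}

We need only two facts about matroids; both can be found in
Schrijver~\cite{Sch}. First, the rank of $X\sub E$ in the cycle matroid
of $G$ is $|V|$ minus the number of components of $(V,X)$. The second is
the following.

\begin{theorem}[Matroid union theorem]\label{t:union}
  Given matroids on $E$ with rank functions $r_1,\dots,r_k$, the largest
  size of a union of $k$ independent sets, one from each matroid, is
  \begin{equation*}
    \min_{X\sub E}\Bigl(|E\sm X|+\sum_{c=1}^k r_c(X)\Bigr).
  \end{equation*}
\end{theorem}

For partitions $\PP,\QQ$ of $V$, let $\PP\vee\QQ$ be their finest common
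coarsening, and let $\PP\triangle\QQ$ be the family of sets that are
parts of exactly one of them.

\begin{lemma}\label{l:join}
  $|\PP\vee\QQ|\leq\frac12(|\PP|+|\QQ|)-\frac16|\PP\triangle\QQ|$.
\end{lemma}
\begin{proof}
  Consider a part of $\PP\vee\QQ$ which is the union of $a$ parts of
  $\PP$ and also of $b$ parts of $\QQ$. If $a=b=1$, it contributes 1 to
  each side. Otherwise, all these $a+b\geq3$ parts belong to
  $\PP\triangle\QQ$, and they contribute $(a+b)/3\geq1$ to the right
  hand side.
\end{proof}

Suppose that $E$ is partitioned into sets $F_i$ indexed by the vertices
of an auxiliary graph $\Gamma$ with $k$ edges. Let $2k_i$ be the degree
of $i$ in $\Gamma$, with loops counted twice. For a set $I$ of indices,
let $d_\Gamma(I)$ be the number of edges of $\Gamma$ leaving $I$.

\begin{lemma}\label{l:lists}
  Suppose that every family $(\QQ_i)_{i\in V(\Gamma)}$ of partitions of
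  $V$ satisfies
  \begin{equation}\label{eq:lists}
    \sum_i\Bigl(e_{F_i}(\QQ_i)-k_i(|\QQ_i|-1)\Bigr)
    +\frac16\sum_{U\sub V}d_\Gamma(I_U)\;\geq\;0,
  \end{equation}
  where $I_U=\{i:U\in\QQ_i\}$. Then $G$ has edge-disjoint spanning trees
  $T_c$, one for each edge $c=ij$ of $\Gamma$, with
  $T_c\sub F_i\cup F_j$.
\end{lemma}
\begin{proof}
  For $c=ij$, let $r_c(X)$ be the rank of $X\cap(F_i\cup F_j)$ in the
  cycle matroid. This is the rank function of a matroid on $E$. Given
  $X\sub E$, let $\QQ_i$ be the partition into the components of
  $(V,X\cap F_i)$. Then $|E\sm X|\geq\sum_i e_{F_i}(\QQ_i)$ and
  $r_c(X)=|V|-|\QQ_i\vee\QQ_j|$. Moreover,
  \begin{equation*}
    \sum_{ij\in E(\Gamma)}|\QQ_i\triangle\QQ_j|=\sum_U d_\Gamma(I_U).
  \end{equation*}
  Lemma~\ref{l:join} and \eqref{eq:lists} now give
  \begin{equation*}
    \sum_c\bigl(|V|-1-r_c(X)\bigr)
    \leq\sum_i k_i(|\QQ_i|-1)-\frac16\sum_U d_\Gamma(I_U)
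    \leq|E\sm X|.
  \end{equation*}
  By Theorem~\ref{t:union}, there are forests $T_c\sub F_i\cup F_j$ whose
  union has at least $k(|V|-1)$ edges. They must be edge-disjoint
  spanning trees.
\end{proof}

\section{Metrics}\label{sec:metric}

In this section, $G=(V,E)$ is a connected graph, $M\sub E$ and
$0<\theta\leq1/10$. Let $\UU$ be the family of nonempty proper subsets of
$V$. We identify a vertex $v$ with the function on $\UU$ that equals 1 on
the sets containing $v$ and 0 elsewhere. For an edge (or any pair of
vertices) $e=uv$, put $\delta_e=|u-v|\in\RR^\UU$. Thus
$d_X=\sum_{e\in X}\delta_e$.

Let $b_e\in\RR^V$ be the difference of the unit vectors of $u$ and $v$,
and let $L_e=b_eb_e^{\mathsf T}$. For a symmetric $V\times V$ matrix $D$,
write $D[U]=\mathbf 1_U^{\mathsf T}D\mathbf 1_U$, so that
$L_e[U]=\delta_e(U)$. As usual, $A\preceq B$ means that $B-A$ is positive
semidefinite.

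A \emph{plan} for $M$ consists of:
\begin{enumerate}[\quad(P1)]
\item a set $R\sub M$ and a matrix $D$ such that
  $\sum_{e\in R}L_e\preceq D$, and $L_e\preceq\theta D$ for each $e\in R$;
\item an assignment of a \emph{parent} in $M\sm R$ to some of the edges
  of $M\sm R$.
\end{enumerate}
We write $f\to e$, and call $f$ a \emph{child} of $e$, if $e$ is the
parent of $f$. The \emph{cost} of the plan is the following function on
$\UU$:
\begin{equation*}
  \cost(U)=\sqrt\theta\,D[U]+\sum_{e\in M\sm R}
  \Bigl|\delta_e(U)-\sum_{f\to e}\delta_f(U)\Bigr|.
\end{equation*}

A probability distribution $y$ on $\UU$ defines a seminorm
$\norm x=\sum_U y(U)|x(U)|$ on $\RR^\UU$. The \emph{length} of $e=uv$ is
$\norm e=\norm{\delta_e}=\norm{u-v}$, and for $X\sub E$ we put
$\norm X=\sum_{e\in X}\norm e=\norm{d_X}$.

The next lemma finds a plan that is cheap on average with respect to $y$.
Its proof charges certain edges to the decrease in length of a tree that
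is simplified scale by scale. Such charging is familiar from the
analyst's travelling salesman theorem~\cite{Jon} and from work on light
spanners~\cite{LS}.

\begin{lemma}\label{l:plan}
  There is an absolute constant $c_1$ such that for every distribution
  $y$ and every spanning tree $T$ of $G$, there is a plan for $M$ in
  which each child is strictly shorter than its parent and
  \begin{equation*}
    \norm{\cost}\leq c_1\bigl(\sqrt\theta\,\norm M+\theta^{-4}\norm T\bigr).
  \end{equation*}
\end{lemma}
\begin{proof}
  To \emph{abandon} an edge $e$ will mean to leave it outside $R$, with
  no parent and no children. It then contributes $\norm e$ to
  $\norm\cost$. We abandon the edges of length 0.

  The \emph{scale} $s(e)$ of any other edge is the integer power of 2
  with $s(e)\leq\norm e<2s(e)$. Let $p$ be the least integer with
  $2^p\geq4/\theta$, and divide the edges into $p=O(1/\theta)$ classes
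  according to $\log_2s(e)$ modulo $p$. Plans for the classes can be
  combined by taking the union of the sets $R$ and the sum of the
  matrices $D$. We may therefore assume that distinct scales differ by a
  factor of at least $4/\theta$, provided that we prove
  \begin{equation}\label{eq:class}
    \norm\cost=O\bigl(\sqrt\theta\,\norm M+\theta^{-3}\norm T\bigr).
  \end{equation}
  Let $M_s$ be the set of edges of scale $s$.

  A \emph{drawn tree} is a finite tree $\tau$, whose edges are real
  intervals of positive length, together with a piecewise affine map
  $\phi\colon\tau\to\RR^\UU$ such that $\norm{\phi(x)-\phi(x')}$ is at
  most the distance between $x$ and $x'$ in $\tau$. It is
  \emph{$r$-dense} if for each $v\in V$ there is $x\in\tau$ with
  $\norm{v-\phi(x)}\leq r$. We start with $T$, giving each edge $e$ the
  length $\norm e+\norm T/|V|$ and extending the identity on $V$
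  affinely. As $\norm T\geq1$, this is a 0-dense drawn tree, and its
  total length is at most $2\norm T$.

  We go through the scales $s$ with $M_s\neq\emptyset$ in increasing
  order. The round for $s$ starts with a $\theta s$-dense drawn tree and
  ends with a $4s$-dense one, which is dense enough for the next round.
  It has four steps.

  \medskip\noindent\emph{Step 1: pruning.}
  Root the tree at any point. Let $\tau_s$ be the subtree formed by the
  root and all points that have a descendant at distance at least
  $\theta s$. Every removed point is within distance $\theta s$ of
  $\tau_s$, so for each $v\in V$ we can fix a point $\hat v\in\tau_s$ with
  \begin{equation}\label{eq:hat}
    \norm{v-\phi(\hat v)}\leq2\theta s.
  \end{equation}
  Since $M_s\neq\emptyset$ and $4\theta<1$, the tree $\tau_s$ is not a
  single point. Its points of degree other than 2 are called
  \emph{nodes}. They divide it into paths called \emph{threads}; let
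  $a_s$ be their number. There are at least $a_s/2$ leaves of $\tau_s$
  other than the root. Below each of them, a path of length $\theta s$
  was removed, and these paths are disjoint. Hence the length of the tree
  has decreased by at least $\theta sa_s/2$.

  \medskip\noindent\emph{Step 2: the set $R$.}
  Divide each thread into the fewest equal segments of length at most
  $\theta s$. Assigning each endpoint to one segment containing it, we
  obtain a partition of $\tau_s$ into \emph{cells}. A subpath of a thread
  of length at most $24s$ meets $O(1/\theta)$ cells. For each cell
  containing some $\hat v$, choose one such vertex $v$ as its
  representative. Let $v^*$ be the representative of the cell of
  $\hat v$. By \eqref{eq:hat}, $\norm{v-v^*}\leq5\theta s$. For
  $e=uv\in M_s$, write $e^*=u^*v^*$ and define
  \begin{equation*}
    L=\sum_{e\in M_s}L_{e^*},\qquad
    D_s=3L+\frac3\theta\sum_{uv\in M_s}\bigl(L_{uu^*}+L_{vv^*}\bigr).
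  \end{equation*}
  Put $e\in M_s$ into $R$ if $L_{e^*}\preceq\theta L$. By the
  Cauchy--Schwarz inequality,
  $L_e\preceq3(L_{e^*}+L_{uu^*}+L_{vv^*})$. Hence
  $\sum_{e\in M_s}L_e\preceq D_s$, and $L_e\preceq\theta D_s$ for
  $e\in R\cap M_s$. The matrix $D=\sum_sD_s$ will thus satisfy (P1).
  Furthermore,
  \begin{equation}\label{eq:D}
    \sum_U y(U)D_s[U]\leq3\sum_{e\in M_s}\bigl(\norm e+10\theta s+10s\bigr)
    \leq36\norm{M_s}.
  \end{equation}

  Let $Z$ be a set of cells, and let $Y$ consist of the edges
  $uv\in M_s\sm R$ such that the cells of $\hat u$ and $\hat v$ are both
  in $Z$. Each $e\in Y$ has $b_{e^*}^{\mathsf T}L^{-1}b_{e^*}>\theta$,
  the inverse being taken on the range of $L$. The sum of these numbers
  is the trace of $L^{-1/2}(\sum_{e\in Y}L_{e^*})L^{-1/2}$, a matrix of
  norm at most 1 and rank at most $|Z|$. Thus $|Y|\leq|Z|/\theta$. By
  Hall's theorem, for each $uv\in M_s\sm R$ we can call one of
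  $\hat u,\hat v$ its \emph{tail} and the other its \emph{head} so that
  each cell contains the tails of at most $\lceil1/\theta\rceil$ edges.

  \medskip\noindent\emph{Step 3: straight and bent edges.}
  Abandon the edges of $M_s\sm R$ whose tail is within distance $12s$ of
  a node. There are $O(\theta^{-2}a_s)$ of them. Call the other edges of
  $M_s\sm R$ \emph{inner}. If the tail of an inner edge is within
  distance $12s$ of a point $x$, then $x$ lies in the interior of the
  thread of that tail. Consequently:
  \begin{enumerate}
  \item[($*$)] for each $x\in\tau_s$, only $O(\theta^{-2})$ inner edges
    have their tail within distance $12s$ of $x$ in $\tau_s$.
  \end{enumerate}
  For an inner edge $e=uv$, let $J_e$ be the path between $\hat u$ and
  $\hat v$ in $\tau_s$, let $|J_e|$ be its length, and put
  $\rho_e=\norm{\phi(\hat u)-\phi(\hat v)}$. By \eqref{eq:hat},
  $0.6s\leq\rho_e\leq2.4s$. Call $e$ \emph{straight} if
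  $|J_e|\leq\rho_e+\theta s$, and \emph{bent} otherwise. If $e$ is
  straight, then $|J_e|\leq2.5s$ and $J_e$ contains no node. We abandon
  the bent edges.

  \medskip\noindent\emph{Step 4: shortening.}
  Choose a maximal sequence of bent edges in which the tail of each is at
  distance more than $12s$, in $\tau_s$, from the tails and heads of all
  earlier ones. If it has $m_s$ terms, then by ($*$) there are
  $O(\theta^{-2}m_s)$ bent edges in all.

  We modify the tree once for each term $e$, in order. Each modification
  deletes an open segment of length at most $6s$ starting at the tail of
  $e$. It also adds a new edge, called a \emph{link}, from that tail
  either to the head of $e$ or to an endpoint of a segment deleted earlier
  in this step. Hence, when we reach $e$, the closed ball of radius $6s$
  around its tail $x$ in $\tau_s$ is a path from which nothing has been
  deleted and to which nothing has been attached. Also, no endpoint of a
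  deleted segment is itself deleted in this step.

  Let $x'$ be the head of $e$ if it is still present. Otherwise, let $x'$
  be a nearest endpoint of the deleted segment containing the head.
  Consider the path from $x$ to $x'$ in the current tree.
  \begin{itemize}
  \item If its length is at most $6s$, then it lies in the above ball, so
    $x'$ is the head and the path is $J_e$. Replace its interior by a
    link of length $\rho_e$.
  \item Otherwise, delete the interior of its initial segment of length
    $6s$, and add a link of length $5.5s$ from $x$ to $x'$. Note that
    $\norm{\phi(x)-\phi(x')}\leq\rho_e+3s\leq5.5s$.
  \end{itemize}
  In both cases, extend $\phi$ affinely to the link. The result is a
  drawn tree, shorter by at least $\theta s$. At the end, each point of
  $\tau_s$ is within distance $3s$ in $\tau_s$ of a surviving point, so
  the tree is $4s$-dense. This completes the round.

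  \medskip
  The length of the tree never increases. Adding up the decreases in
  Steps 1 and 4, we obtain
  \begin{equation}\label{eq:drop}
    \sum_s s(a_s+m_s)=O(\theta^{-1}\norm T).
  \end{equation}
  The abandoned edges therefore have total length
  $O(\theta^{-3}\norm T)$. In view of \eqref{eq:D}, it remains to choose
  parents for the straight edges and to bound their contribution to
  $\norm\cost$.

  Let $\Omega$ be the initial tree with all the links of all the rounds
  attached. Every $\tau_s$ is a subset of $\Omega$, and by
  \eqref{eq:drop}, $\Omega$ has total length $O(\theta^{-1}\norm T)$. By
  ($*$), the straight edges can be colored with $O(\theta^{-2})$ colors
  so that edges of equal color and scale have disjoint paths.

  For a straight edge $f$, consider the straight edges $e$ of the same
  color with $s(e)>s(f)$ and $J_e\cap J_f\neq\emptyset$. If there are
  any, choose one of least scale as the \emph{successor} of $f$. Make the
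  successor $e$ the parent of $f$ if $J_f\sub J_e$. Children are then
  strictly shorter than their parents. Suppose that distinct edges $f,f'$
  of one color have intersecting paths, say with $s(f)<s(f')$. Then $f$
  has a successor of scale at most $s(f')$, which cannot be the successor
  of $f'$. Thus edges with a common successor have disjoint paths, and so
  do the edges of one color that have no successor.

  For a path $J$ in $\Omega$, let $\mu(J)\in\RR^\UU$ be the vector of
  total variations of the coordinates of $\phi$ along $J$. This is
  additive in $J$, and $\norm{\mu(J)}\leq|J|$. If $e=uv$ is straight, then
  $\mu(J_e)-|\phi(\hat u)-\phi(\hat v)|$ is a nonnegative vector of norm
  at most $|J_e|-\rho_e\leq\theta s(e)$. With \eqref{eq:hat}, this gives
  $\norm{\mu(J_e)-\delta_e}\leq5\theta\norm e$. Since the paths of the
  children of $e$ are disjoint subpaths of $J_e$,
  \begin{equation*}
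    \Bigl\|\delta_e-\sum_{f\to e}\delta_f\Bigr\|
    \leq|J_e|-\sum_{f\to e}|J_f|
    +5\theta\Bigl(\norm e+\sum_{f\to e}\norm f\Bigr).
  \end{equation*}
  The sum over all straight edges $e$ is at most $10\theta\norm M$ plus
  the sum of $|J_f|$ over the straight edges $f$ with no parent. These
  are of three kinds.

  \begin{enumerate}[(a)]
  \item The edge $f$ has no successor. For each color, these paths are
    disjoint subsets of $\Omega$. Their total length over all colors is
    $O(\theta^{-3}\norm T)$.

  \item The path $J_f$ contains an endpoint of $J_e$, where $e$ is the
    successor of $f$. There are at most two such $f$ for each $e$, and
    $|J_f|\leq2.5s(f)\leq\theta\norm e$. The total is at most
    $2\theta\norm M$.

  \item The path $J_f$ branches off from $J_e$ at an interior point $w$
    of $J_e$, where $e$ is the successor of $f$. Then $J_e\cup J_f$
    contains three directions at $w$, while $w$ has degree 2 in
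    $\tau_{s(f)}$. Every later tree lies in the union of $\tau_{s(f)}$
    and the links added at scales $s\geq s(f)$, so $w$ is an end of such
    a link. A given point lies in at most one path $J_f$ of each scale
    and color. Hence a link added at scale $s$ accounts for length $O(s)$
    in each color. By \eqref{eq:drop}, the total is
    $O(\theta^{-3}\norm T)$.
  \end{enumerate}
  This proves \eqref{eq:class} and the lemma.
\end{proof}

\section{Signings}\label{sec:sign}

We now use plans to split a set of edges into two halves. The edges in
(P1) are handled by a theorem of Kyng, Luh and Song~\cite{KLS}, which
refines the solution of the Kadison--Singer problem by Marcus, Spielman
and Srivastava~\cite{MSS}:

\begin{theorem}\label{t:kls}
  For any $u_1,\dots,u_n\in\RR^d$, there are signs $\chi_i\in\{-1,1\}$
  such that, in the operator norm,
  \begin{equation*}
    \Bigl\|\sum_i\chi_iu_iu_i^{\mathsf T}\Bigr\|
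    \leq4\Bigl\|\sum_i(u_iu_i^{\mathsf T})^2\Bigr\|^{1/2}.
  \end{equation*}
\end{theorem}

The other edges are signed one at a time, each passing its error on to
its children, in the manner of sigma-delta quantization~\cite{DD}. A
\emph{random plan} is a probability distribution on finitely many plans.
It is \emph{ordered} if there is one linear order of $M$ in which, for
each of these plans, all parents precede their children.

\begin{lemma}\label{l:round}
  For every ordered random plan, there is $\chi\colon M\to\{-1,1\}$ such
  that for all $U\in\UU$,
  \begin{equation*}
    \Bigl|\sum_{e\in M}\chi(e)\delta_e(U)\Bigr|\leq8\,\EE\cost(U).
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $q_e$ be the probability that $e\notin R$. Put
  $R^*=\{e\in M:q_e<1/2\}$ and $A=2\,\EE D$. By (P1),
  $\sum_{e\in R^*}L_e\preceq A$, and $L_e\preceq\theta A$ for $e\in R^*$.
  Working on the range of $A$, let $u_e=A^{-1/2}b_e$ for $e\in R^*$. Then
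  $u_e^{\mathsf T}u_e\leq\theta$, and hence
  $\sum_e(u_eu_e^{\mathsf T})^2$ has norm at most $\theta$.
  Theorem~\ref{t:kls} gives signs on $R^*$ with
  \begin{equation}\label{eq:first}
    \Bigl|\sum_{e\in R^*}\chi(e)\delta_e(U)\Bigr|
    \leq4\sqrt\theta\,A[U]=8\sqrt\theta\;\EE D[U].
  \end{equation}

  Next, go through $M$ in the given order, defining numbers
  $z_e\in[-2,2]$ and the remaining signs. When $e$ is reached, let $h_e$
  be the expected value of $z$ at the parent of $e$, counted as 0 in the
  plans where $e$ has no parent. An edge with a parent is outside $R$, so
  $|h_e|\leq2q_e$.

  If $e\in R^*$, choose $z_e\in[-2,2]$ with $q_ez_e=h_e$. If
  $e\notin R^*$, choose $\chi(e)$ so that $\chi(e)h_e\leq0$. Then
  $|h_e+\chi(e)|\leq\max\{|h_e|,1\}\leq2q_e$, and we can choose
  $z_e\in[-2,2]$ with $q_ez_e=h_e+\chi(e)$. It follows that
  \begin{equation*}
    \sum_{e\in M\sm R^*}\chi(e)\delta_e
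    =\sum_{e\in M}(q_ez_e-h_e)\delta_e
    =\EE\sum_{e\in M\sm R}z_e\Bigl(\delta_e-\sum_{f\to e}\delta_f\Bigr).
  \end{equation*}
  Together with $|z_e|\leq2$ and \eqref{eq:first}, this proves the lemma.
\end{proof}

The minimax theorem would turn Lemma~\ref{l:plan} into a random plan that
is cheap on every cut, but this random plan need not be ordered. A fixed
point argument supplies the order as well.

\begin{lemma}\label{l:half}
  There is an absolute constant $c_2$ with the following property. If $G$
  has $k$ edge-disjoint spanning trees, $m\geq1$ and $M\sub E$ is
  $m/k$-thin, then $M$ can be partitioned into sets $M',M''$ such that
  \begin{equation*}
    |d_{M'}(U)-d_{M''}(U)|\leq c_2\,m^{8/9}\,\frac{d(U)}k
    \qquad\text{for all }U\in\UU.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $\theta=m^{-2/9}/10$. For a plan $\pi$, define $g_\pi\in\RR^\UU$ by
  \begin{equation*}
    g_\pi(U)=\cost_\pi(U)
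    -2c_1\Bigl(\sqrt\theta\,d_M(U)+\theta^{-4}\,\frac{d(U)}k\Bigr).
  \end{equation*}
  Let $O_\pi$ be the set of distributions $y$ such that
  $\langle g_\pi,y\rangle<0$ and each child in $\pi$ is strictly shorter
  than its parent with respect to $y$. These sets are open in the simplex
  of all distributions on $\UU$. They cover it: for any $y$, one of the
  $k$ trees has $0<\norm T\leq\norm E/k$, and Lemma~\ref{l:plan} applies.

  Choose a finite subcover and a continuous partition of unity
  $(\lambda_\pi)$ subordinate to it. The function
  $g(y)=\sum_\pi\lambda_\pi(y)g_\pi$ is continuous and satisfies
  $\langle g(y),y\rangle<0$. Let $g^+(y)$ be its coordinatewise positive
  part, and let $\gamma(y)$ be the sum of the coordinates of $g^+(y)$. As
  in Nash's equilibrium theorem~\cite{Nas}, apply Brouwer's theorem to
  the map
  \begin{equation*}
    y\longmapsto\frac{y+g^+(y)}{1+\gamma(y)}.
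  \end{equation*}
  At a fixed point $y$, we have $g^+(y)=\gamma(y)y$. If $\gamma(y)>0$,
  then $g(y)$ is positive on the support of $y$, contradicting
  $\langle g(y),y\rangle<0$. Hence all coordinates of $g(y)$ are
  nonpositive.

  Choose the plan $\pi$ with probability $\lambda_\pi(y)$. Whenever this
  probability is positive, $y\in O_\pi$. Sorting $M$ by decreasing length
  with respect to $y$ therefore shows that the random plan is ordered.
  For every $U\in\UU$,
  \begin{equation*}
    \EE\cost(U)\leq2c_1\bigl(\sqrt\theta\,m+\theta^{-4}\bigr)\frac{d(U)}k
    =O(m^{8/9})\,\frac{d(U)}k.
  \end{equation*}
  The signs from Lemma~\ref{l:round} give the required partition.
\end{proof}

\section{Proof of Theorem~\ref{t:general}}\label{sec:proof}

Let $G$ satisfy \eqref{eq:hyp}. By Theorem~\ref{t:nwt}, it has $k$
edge-disjoint spanning trees. For $X\sub E$ and $U\in\UU$, define the
\emph{share} of $X$ in the cut $U$ as
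\begin{equation*}
  \sigma_X(U)=k\,\frac{d_X(U)}{d(U)}.
\end{equation*}
Then \eqref{eq:goal} says that $|\sigma_X-m|\leq Cm^{9/10}$. Inequalities
between functions on $\UU$ are meant pointwise.

Let $\ell_0$ be sufficiently large in terms of $\Lambda$. If $k<2\ell_0$,
then any partition into $k$ connected spanning subgraphs works with
$C=2\ell_0$. Otherwise, write $k=2^r\ell$, where $r\geq1$ is an integer
and $\ell$ is a real number with $\ell_0\leq\ell<2\ell_0$.

We first divide $E$ into pieces indexed by $0,\dots,2^r-1$. A \emph{block}
of \emph{height} $t$ is a set of $2^t$ consecutive indices starting at a
multiple of $2^t$. We write $t(B)$ for the height of a block $B$ and, if
it is positive, $B'$ and $B''$ for the lower and upper halves of $B$.
Blocks of height 0 are identified with indices. Define integers $k_B$ by
taking $k_B=k$ for the block of height $r$, and
\begin{equation*}
  k_{B'}=\lfloor k_B/2\rfloor,\qquad k_{B''}=\lceil k_B/2\rceil.
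\end{equation*}
Then $|k_B-2^{t(B)}\ell|<1$ for every block $B$.

\begin{lemma}\label{l:pieces}
  There is a partition of $E$ into sets $F_0,\dots,F_{2^r-1}$ with the
  following property. Put $F_B=\bigcup_{i\in B}F_i$,
  $\eps_B=\sigma_{F_B}-k_B$ and, for blocks of positive height,
  $\Delta_B=\eps_{B'}-\eps_{B''}$. Then every block $B$ of height $t$
  satisfies
  \begin{equation*}
    \sigma_{F_B}\leq2^{t+1}\ell,\qquad
    |\eps_B|=O\bigl((2^t\ell)^{8/9}\bigr),\qquad
    |\Delta_B|=O\bigl((2^t\ell)^{8/9}\bigr).
  \end{equation*}
\end{lemma}
\begin{proof}
  We construct the sets $F_B$ from the top down, starting with $E$, and
  maintain the bound $|\Delta_B|\leq(2c_2+1)(2^{t(B)}\ell)^{8/9}$. The top
  block has $\eps_B=0$. For any block $A$ of positive height, we have
  $\eps_{A'}=(\eps_A+\Delta_A)/2$ and $\eps_{A''}=(\eps_A-\Delta_A)/2$.
  Therefore
  \begin{equation}\label{eq:haar}
    \eps_B=\sum_{A\supsetneq B}\pm2^{t(B)-t(A)}\Delta_A,
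  \end{equation}
  where the sign is positive exactly when $B\sub A'$.

  Suppose that $F_B$ has been constructed, and let $t=t(B)$. Summing a
  geometric series in \eqref{eq:haar} gives
  $|\eps_B|=O((2^t\ell)^{8/9})$. Since $\ell_0$ is large, this implies
  $\sigma_{F_B}\leq2^{t+1}\ell$. If $t>0$, split $F_B$ into $F_{B'}$ and
  $F_{B''}$ by Lemma~\ref{l:half} with $m=2^{t+1}\ell$. As
  $|k_{B'}-k_{B''}|\leq1$, the bound on $\Delta_B$ follows.
\end{proof}

Next, we arrange the pieces in a grid. Let $w_0,\dots,w_9$ be the
standard basis of $\mathbb Z^{10}$. Place the index with binary expansion
$i=\sum_ji_j2^j$ at the point
\begin{equation*}
  \sum_j i_j\,2^{\lfloor j/10\rfloor}\,w_{j\bmod10}.
\end{equation*}
Let $H$ be the graph joining two indices whose points are at Euclidean
distance~1. Its maximum degree is at most 20. A block $B$ of height $t$
fills a box with $2^{\lfloor t/10\rfloor}$ or $2^{\lceil t/10\rceil}$
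points along each side, and $B'$ and $B''$ are obtained by bisecting this
box across one coordinate direction. The point of the arrangement is that
the total error of a set of pieces is controlled by its boundary in $H$:

\begin{lemma}\label{l:grid}
  Every set $I$ of indices satisfies
  $\bigl|\sum_{i\in I}\eps_i\bigr|=O(\ell^{8/9})\,d_H(I)$.
\end{lemma}
\begin{proof}
  By \eqref{eq:haar},
  \begin{equation*}
    \sum_{i\in I}\eps_i=\sum_{A:\,t(A)\geq1}
    2^{-t(A)}\Delta_A\bigl(|I\cap A'|-|I\cap A''|\bigr).
  \end{equation*}
  Partition a box $A$ of height $t$ into lines in the direction in which
  it is bisected. Each line has the same number of points in $A'$ as in
  $A''$, and this number is at most $2^{t/10}$. A line contained in $I$
  or disjoint from $I$ contributes nothing to $|I\cap A'|-|I\cap A''|$.
  Any other line contains an edge of $H$ leaving $I$. Since the blocks of
  one height are disjoint,
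  \begin{equation*}
    \Bigl|\sum_{i\in I}\eps_i\Bigr|
    \leq\sum_{t\geq1}2^{-t}\cdot O\bigl((2^t\ell)^{8/9}\bigr)
    \cdot2^{t/10}\,d_H(I).
  \end{equation*}
  The series converges because $1/10<1/9$.
\end{proof}

Let $q=\lfloor\ell/40\rfloor$. Form $\Gamma$ from $H$ by replacing each
edge with $2q$ parallel edges and adding $k_i-q\deg_H(i)\geq0$ loops at
each index $i$. Then $i$ has degree $2k_i$, and $\Gamma$ has exactly $k$
edges. We check the hypothesis of Lemma~\ref{l:lists}.

Let partitions $\QQ_i$ be given. Call $U\in\UU$ \emph{large} if
$d(U)>\Lambda k$, and \emph{small} otherwise. Using
$d_{F_i}(U)=(k_i+\eps_i(U))\,d(U)/k$ and \eqref{eq:hyp}, we obtain
\begin{align*}
  e_{F_i}(\QQ_i)
  &=\frac{k_i}k\,e(\QQ_i)
    +\sum_{U\in\QQ_i\cap\,\UU}\eps_i(U)\frac{d(U)}{2k}\\
  &\geq k_i(|\QQ_i|-1)
    +\sum_{\text{large }U\in\QQ_i}
      \Bigl(\frac{k_i}\Lambda+\frac{\eps_i(U)}2\Bigr)\frac{d(U)}k
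    +\sum_{\text{small }U\in\QQ_i}\eps_i(U)\frac{d(U)}{2k}.
\end{align*}
The terms for large sets are nonnegative, since $k_i>\ell-1$,
$|\eps_i|=O(\ell^{8/9})$ and $\ell_0$ is large. The left hand side of
\eqref{eq:lists} is therefore at least
\begin{equation*}
  \sum_{\text{small }U}\Bigl(\frac q3\,d_H(I_U)
  -\frac\Lambda2\Bigl|\sum_{i\in I_U}\eps_i(U)\Bigr|\Bigr).
\end{equation*}
By Lemma~\ref{l:grid}, each term is at least
$\bigl(q/3-O(\Lambda\ell^{8/9})\bigr)d_H(I_U)$, which is nonnegative for
large $\ell_0$. Lemma~\ref{l:lists} now provides $k$ edge-disjoint
spanning trees $T_c$ with $T_c\sub F_i\cup F_j$ for $c=ij$. Each of them
has share at most $4\ell$ in every cut.

It remains to distribute the unused edges and to order the sets. Give
each edge of $\Gamma$ one of its ends as its \emph{owner}, dividing each
bundle of $2q$ parallel edges equally between its two ends. Then $i$ owns
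exactly $k_i$ edges. Add the unused edges of $F_i$ to one of the trees
$T_c$ with $c$ owned by $i$, and call the resulting sets $E_c$. They
partition $E$ into the edge sets of connected spanning subgraphs, and
still $E_c\sub F_i\cup F_j$ for $c=ij$. Number them in increasing order
of their owners.

For a block $B$ of height $t$, let $X_B$ be the union of the $k_B$ sets
owned by the indices in $B$. Any edge in the symmetric difference of
$X_B$ and $F_B$ lies in a piece $F_i$ such that $i$ is an end of an edge
of $H$ leaving $B$. From the side lengths of the box,
$d_H(B)=O(2^{9t/10})$. Each piece has share at most $2\ell$, so
Lemma~\ref{l:pieces} yields
\begin{equation}\label{eq:block}
  |\sigma_{X_B}-k_B|\leq|\eps_B|+4\ell\,d_H(B)=O(\ell\,2^{9t/10}).
\end{equation}

Finally, let $X$ be the union of $m$ consecutive sets $E_c$. Apart from
at most $4\ell$ sets at the two ends, these are exactly the sets owned by
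an interval of at most $m$ indices. This interval is a disjoint union of
blocks, with at most two of each height. Summing \eqref{eq:block} over
these blocks and adding the sets at the ends, we get
\begin{equation*}
  |\sigma_X-m|=O\bigl(\ell\,m^{9/10}+\ell^2\bigr).
\end{equation*}
Since $\ell<2\ell_0$ and $\ell_0$ depends only on $\Lambda$, this is
\eqref{eq:goal}. Theorem~\ref{t:general}, and with it
Theorem~\ref{t:main}, is proved.

\end{document}
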